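\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title[Classical solutions of mean field games]{Classical solutions of mean field games with local coupling in dimensions three and four}
\author{Claude}
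\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Time-dependent second order mean field games with the local coupling $m^r$ have been conjectured to admit classical solutions for every $r>0$. For general Hamiltonians of quadratic growth this was known for $(d-2)r<2$, which covers all exponents only in dimension $d\le2$. We prove the conjecture in dimensions three and four for uniformly convex Hamiltonians with bounded Hessian, and we enlarge the range to $(d-4)r<2$ in higher dimensions. For the Hamiltonians $h(x)|p|^2+B(x)\cdot p+V(x)$ we prove it in every dimension. The game corresponds to a McKean--Vlasov control problem in the probabilistic weak formulation. The central estimate says that the squared BMO norm of the optimal control is at most logarithmic in the maximum of the density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the regularity of equilibria in mean field games where each player pays for the density of the population \emph{at her own position}. We describe the problem informally first. A player moves on the torus $\T^d$ according to $dX_t=\alpha_t\,dt+\sqrt2\,dW^\alpha_t$. Given the density $m$ of the population, she minimizes
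\[
\E^\alpha\Big[\int_0^T L(X_t,\alpha_t)+f(m(t,X_t))\,dt+g(X_T)\Big].
\]
The function $f$ is nondecreasing, and the model case is $f(m)=m^r$. If $H$ is the Hamiltonian associated with $L$, equilibria are described by the system of Lasry and Lions \cite{LL},
\begin{equation}\label{eq:mfg}
\begin{cases}
-\partial_tu-\Delta u+H(x,Du)=f(m) &\text{in }(0,T)\times\T^d,\\
\partial_tm-\Delta m-\dv\big(mH_p(x,Du)\big)=0&\text{in }(0,T)\times\T^d,\\
m(0)=m_0,\qquad u(T)=g.
\end{cases}
\end{equation}

The question is whether smooth data produce smooth solutions. By parabolic regularity it suffices to bound $m$. The usual route to such a bound goes through the drift $H_p(x,Du)$, which is in turn estimated in terms of $m^r$, and this loop closes only for small $r$. When $H$ is purely quadratic, the Hopf--Cole transform removes the difficulty, and solutions are smooth for all $r$ \cite[Theorem 4.1]{CLLP}. For general Hamiltonians of quadratic growth, the best result we know of is that of Cirant and Goffi \cite[Theorem 1.4]{CG}, which requires
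\[
r<\frac{2}{d-2}.
\]
They raise the conjecture that no restriction on $r$ is needed. Goffi \cite{Goffi} lists the case of quadratic growth with $d\ge3$ as an open problem. In three dimensions, the range above does not even contain $f(m)=m^2$.

\subsection{Main contributions}

Our first result, Theorem \ref{thm:main}, gives a unique smooth solution of \eqref{eq:mfg} whenever $H_{pp}$ is bounded above and below and
\[
(d-4)\,r<2 .
\]
No smallness is required of the horizon or the data. In dimensions three and four the condition holds for every $r$. Our second result, Theorem \ref{thm:iso}, removes the restriction in every dimension when $H$ behaves like $h(x)|p|^2$ for large $p$. This class contains the model Hamiltonians of \cite{CG} with quadratic growth.

Both results rest on the estimate
\begin{equation}\label{eq:introlog}
\|u\|_\infty+\|\hat\alpha\|_{BMO}^2\le C\log\big(2+\|m\|_\infty\big)
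\end{equation}
for the optimal control $\hat\alpha=-H_p(X,Du)$, which is valid for all $d$ and $r$. It allows us to lose any power of $\|u\|_\infty$ in the other estimates, provided that we gain a small power of $\|m\|_\infty$. For Theorem \ref{thm:main}, the gain comes from differentiating the system in time as well as in space, and from using the two resulting estimates at different scales.

To summarize, we prove:
\begin{itemize}
\item existence of classical solutions for every power coupling in dimensions three and four, and for $r<2/(d-4)$ in dimension $d\ge5$;
\item existence of classical solutions for every power coupling and every dimension, for asymptotically isotropic Hamiltonians;
\item exponential integrability of the value function and the bound \eqref{eq:introlog}, with no restriction on $d$ or $r$.
\end{itemize}

\subsection{How the weak formulation enters}

Carmona, Tangpi and Zhang \cite{CTZ} study McKean--Vlasov control in the weak formulation, where the control changes the probability measure and the state process stays fixed. The adjoint equation then contains the linear derivative of the cost and no derivative in the state. They obtain a quantitative optimality gap by evaluating this single equation under two different measures \cite[Theorem 2.10]{CTZ}. They also show that the optimal control belongs to BMO, by bounding the adjoint process \cite[Theorem 2.12]{CTZ}.

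System \eqref{eq:mfg} is the optimality condition of a problem of this kind. The linear derivative of the interaction cost is $f(m)$, and the adjoint process is $Y_t=u(t,X_t)$. The theorems of \cite{CTZ} do not apply, because they assume a bound on the linear derivative, and this bound is what we have to prove. Our argument has three points of contact with theirs.

First, we evaluate the exponential $e^{\gamma Y}$ under the optimal law and under the law of an uncontrolled particle. In the difference, the coupling has a favorable sign wherever $m$ is large. This gives \eqref{eq:introlog}.

Second, we follow them in deducing a BMO bound from a bound on the adjoint process. A BMO control moves a particle by a distance of order $\sqrt t$ in time $t$, however large the control is pointwise. This prevents concentration immediately after the initial time, where our estimate on time derivatives is not available.

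Third, all our estimates on derivatives are expectations under the optimal law, so they need no lower bound on $m$. Products of the control with a variation of the solution are handled by an analogue of \'Emery's inequality, which appears in the analysis of the variation process in \cite{CTZ}.

\subsection{Related work}

Weak solutions of \eqref{eq:mfg} exist with essentially no restriction on the growth of the coupling, by work of Porretta \cite{Por} and of Cardaliaguet, Graber, Porretta and Tonon \cite{CGPT}. Classical solutions for small exponents were constructed by Gomes, Pimentel and S\'anchez-Morgado \cite{GPS1,GPS2}. Cirant and Goffi \cite{CG} extended these results through maximal regularity for Hamilton--Jacobi equations. For the \emph{stationary} system with quadratic growth, Goffi and Pediconi \cite{GP} reach the exponent $2/(d-4)$. Theorem \ref{thm:main} thus brings the time-dependent theory to the same threshold.

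Several of our tools have a history. The second order estimate in space goes back to Lasry and Lions and is central in \cite{GPS1,CG}. Estimates on time derivatives derived from convexity are known for first order games, see Prosinski and Santambrogio \cite{PS} and Graber and M\'esz\'aros \cite{GM}. Exponential test functions are a standard device for Bellman systems with quadratic growth; for systems with mean field dependence see Bensoussan, Breit and Frehse \cite{BBF}. The functional used for Theorem \ref{thm:iso} is a product of powers of Hopf--Cole variables, in the spirit of \cite{CLLP}. Our gradient bound is a doubling argument of Ishii--Lions type \cite{IL}, and the facts about BMO are classical \cite{Kaz}. Closing an estimate by means of a logarithmic inequality is an idea familiar from Brezis and Gallouet \cite{BG}.

The rest of the paper is organized as follows. Section \ref{sec:results} contains the assumptions and the statements, and Section \ref{sec:disc} discusses their scope. The logarithmic bound is proved in Section \ref{sec:log} and the local estimates in Section \ref{sec:local}. Section \ref{sec:exist} completes the proofs of the existence results.

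\section{Preliminaries and main results}\label{sec:results}

\subsection{Notation}

We fix $T>0$ and $d\ge3$, and identify functions on $\T^d=\R^d/\mathbb Z^d$ with periodic functions on $\R^d$. When no domain is indicated, $\int$ is the integral over $\T^d$ and $\iint$ is the integral over $(0,T)\times\T^d$. Averages are written $\fint$, and $B_R(x)$ is the ball of radius $R$ around $x$. The symbols $D$ and $\Delta$ refer to the space variable. Relative entropy is denoted by $\mathcal H(\cdot\,\|\,\cdot)$.

The letters $C$ and $c$ denote positive constants that depend only on the data and may change from line to line. A \emph{smooth solution} of \eqref{eq:mfg} is a solution with $u,m\in C^\infty([0,T]\times\T^d)$ and $m>0$.

\subsection{Problem formulation}

\begin{assumption}\label{asmp}
There are $\Lambda\ge1$ and $r>0$ for which the following hold.
\begin{itemize}
\item[(i)] $H\in C^\infty(\T^d\times\R^d)$ satisfies
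\[
\Lambda^{-1}I\le H_{pp}\le\Lambda I,\qquad |H_{px}|\le\Lambda(1+|p|),\qquad |H_{xx}|\le\Lambda(1+|p|^2).
\]
\item[(ii)] $f\in C^\infty((0,\infty))$ is bounded from below and satisfies
\[
0\le sf'(s)\le\Lambda(1+s^r)\quad\text{for }s>0,\qquad sf'(s)\ge\Lambda^{-1}s^r\quad\text{for }s\ge1 .
\]
\item[(iii)] $g,m_0\in C^\infty(\T^d)$, $m_0>0$ and $\int m_0=1$.
\end{itemize}
\end{assumption}

We next define the associated control problem. Let $(\Omega,\cF,\P)$ carry a Brownian motion $W$ and an independent random variable $\xi\in[0,1)^d$ with density $m_0$. Let $(\cF_t)$ be the completed filtration they generate, and put $X_t=\xi+\sqrt2W_t$. The set $\mathbb A$ of admissible controls consists of the progressively measurable $\R^d$-valued processes $\alpha$ for which
\[
\frac{d\P^\alpha}{d\P}=\exp\Big(\frac1{\sqrt2}\int_0^T\alpha_t\cdot dW_t-\frac14\int_0^T|\alpha_t|^2dt\Big)
\]
defines a probability measure with $\E^\alpha[\int_0^T|\alpha_t|^2dt]<\infty$. Under $\P^\alpha$ we have $dX_t=\alpha_t\,dt+\sqrt2\,dW^\alpha_t$ for a Brownian motion $W^\alpha$. The law of $X_t$ on $\T^d$ has a density $m^\alpha(t)$. With
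\[
L(x,a)=\sup_{p\in\R^d}\{-a\cdot p-H(x,p)\},\qquad F(s)=\int_0^sf,
\]
the cost is
\[
J(\alpha)=\E^\alpha\Big[\int_0^TL(X_t,\alpha_t)\,dt+g(X_T)\Big]+\iint F(m^\alpha).
\]
We always take the BMO norm of a control under its own law. That is, $\|\alpha\|_{BMO}^2$ is the smallest constant that almost surely bounds $\E^\alpha[\int_t^T|\alpha_s|^2ds\mid\cF_t]$ for every $t$.

\subsection{Existence of classical solutions}

\begin{theorem}\label{thm:main}
Let Assumption \ref{asmp} hold with $(d-4)r<2$. Then \eqref{eq:mfg} has a unique smooth solution. In particular, this holds for every $r>0$ when $d=3$ or $d=4$.
\end{theorem}

\begin{theorem}\label{thm:iso}
Let Assumption \ref{asmp} hold, with $d$ and $r$ arbitrary. Suppose that for some positive $h\in C^\infty(\T^d)$ and some constant $C$,
\begin{equation}\label{eq:iso}
|H_p(x,p)-2h(x)p|\le\frac{h(x)|p|}{10+5rd}+C\qquad\text{for all }x,p .
\end{equation}
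Then \eqref{eq:mfg} has a unique smooth solution.
\end{theorem}

To a smooth solution we associate the bounded control
\[
\hat\alpha_t=-H_p\big(X_t,Du(t,X_t)\big).
\]
Uniqueness for the linear Fokker--Planck equation gives $m^{\hat\alpha}=m$. We obtain the following counterpart of \cite[Theorems 2.10 and 2.12]{CTZ} for local interactions.

\begin{corollary}\label{cor:control}
Under the hypotheses of Theorem \ref{thm:main} or Theorem \ref{thm:iso}, the smooth feedback control $\hat\alpha$ is the unique minimizer of $J$ over $\mathbb A$. Moreover,
\begin{equation}\label{eq:gap}
J(\alpha)-J(\hat\alpha)\ge\frac2\Lambda\,\mathcal H(\P^\alpha\,\|\,\P^{\hat\alpha})\qquad\text{for all }\alpha\in\mathbb A .
\end{equation}
\end{corollary}

\subsection{The logarithmic bound}

The following a priori estimate is common to both existence proofs.

\begin{theorem}\label{thm:log}
Let Assumption \ref{asmp} hold, with $d$ and $r$ arbitrary. There are $\gamma,C>0$, depending only on the data, such that every smooth solution satisfies
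\[
\sup_{t\in[0,T]}\int e^{\gamma u(t)}\le C,\qquad \|u\|_\infty+\|\hat\alpha\|^2_{BMO}\le C\log\big(2+\|m\|_\infty\big).
\]
\end{theorem}

\section{Discussion and examples}\label{sec:disc}

\subsection{Examples}

Assumption \ref{asmp}(ii) holds for $f(s)=s^r$. Assumption \ref{asmp}(i) holds for
\[
H(x,p)=a(x)p\cdot p+B(x)\cdot p+V(x)
\]
with smooth coefficients and a positive definite matrix $a(x)$. The Hopf--Cole transform linearizes the Hamilton--Jacobi equation only when $a$ is a constant multiple of the identity. Theorem \ref{thm:main} covers every such $a$ and every $r$ in dimensions three and four. If $a(x)=h(x)I$, then \eqref{eq:iso} holds for all $d$ and $r$. More generally, \eqref{eq:iso} holds whenever $H_p(x,p)=2h(x)p+o(|p|)$ uniformly in $x$.

\subsection{The exponent}

The following heuristic explains the proof of Theorem \ref{thm:main}, and is not used in it. For $f(m)=m^r$ and a homogeneous $H(p)$ of degree two, the system is invariant under
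\[
(u,m)\mapsto\big(u(\lambda^2t,\lambda x),\lambda^{2/r}m(\lambda^2t,\lambda x)\big).
\]
Consider a peak of $m$ with width $\rho$, height $\rho^{-2/r}$ and duration $\rho^2$. It contributes
\[
\rho^{d-2-2/r}\ \text{ to }\iint f'(m)|Dm|^2\qquad\text{and}\qquad\rho^{d-4-2/r}\ \text{ to }\iint f'(m)|\partial_tm|^2 .
\]
The known bound on the first integral excludes small peaks when $(d-2)r<2$. A bound on the second would exclude them when $(d-4)r<2$.

Two difficulties remain. A peak that lasts much longer than $\rho^2$ costs little in the second integral, which is why Proposition \ref{prop:twoscale} uses an intermediate scale. Also, the estimate on $\partial_tm$ degenerates as $t\downarrow0$, which is why we need Lemma \ref{lem:initial}.

\subsection{What is not covered}

We do not decide the conjecture of \cite{CG} in its full generality. We make no claim when $d\ge5$, $r\ge2/(d-4)$ and \eqref{eq:iso} fails, nor for Hamiltonians of subquadratic or superquadratic growth. We also use an upper bound on $H_{pp}$, which \cite{CG} does not require.

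\section{Proof of the logarithmic bound}\label{sec:log}

In this section and the next, Assumption \ref{asmp} holds and $(u,m)$ is a smooth solution.

\subsection{The adjoint equation and preliminary estimates}

We replace $H(x,p)$ by $H(x,p+Dg)-\Delta g-c_1$, $f$ by $f+c_2$, and $u$ by $u-g+(c_1+c_2)(T-t)$. This leaves $m$ and $\hat\alpha$ unchanged. It preserves Assumption \ref{asmp} and condition \eqref{eq:iso}, up to the values of $\Lambda$ and $C$. Choosing $c_1$ and $c_2$ large, we may assume
\[
g=0,\qquad H(\cdot,0)\le0,\qquad f\ge1 .
\]
The assumptions then give
\begin{gather}
-C\le H\le C(1+|p|^2),\qquad |H_p|\le C(1+|p|),\qquad|H_x|\le C(1+|p|^2),\label{eq:H}\\
c(1+s^r)\le f(s)\le C(1+s^r),\qquad sf'(s)\le Cf(s),\qquad0\le F(s)\le sf(s).\label{eq:f}
\end{gather}
We write $f$ and $f'$ for $f(m)$ and $f'(m)$, and we set
\begin{gather*}
A=1+\|u\|_\infty,\qquad K=\|m\|_\infty\ge1,\qquad w=\log m,\\
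b=H_p(x,Du),\qquad q=(|Du|^2+f)^{1/2}\ge1,\qquad\cL=\partial_t+\Delta-b\cdot D .
\end{gather*}
Note that $|b|\le Cq$. The operator $\cL$ is the generator of $(t,X_t)$ under $\P^{\hat\alpha}$, and
\begin{equation}\label{eq:dynkin}
\frac d{dt}\int m\phi=\int m\,\cL\phi,\qquad \cL(\phi\psi)=\phi\cL\psi+\psi\cL\phi+2D\phi\cdot D\psi .
\end{equation}
Since $p\cdot H_p-H\ge-H(x,0)+|p|^2/(2\Lambda)$, the first equation of \eqref{eq:mfg} gives
\begin{equation}\label{eq:Lu}
-\cL u=f+b\cdot Du-H(x,Du)\ge f+\frac{|Du|^2}{2\Lambda}\ge\frac{q^2}{2\Lambda}.
\end{equation}

\begin{lemma}\label{lem:bmo}
We have $0\le u\le CK^r$ and $\|\hat\alpha\|_{BMO}^2\le CA$.
\end{lemma}

\begin{proof}
By It\^o's formula, $Y_t=u(t,X_t)$ and $Z_t=\sqrt2Du(t,X_t)$ solve the adjoint equation
\[
Y_t=\int_t^T(-\cL u)(s,X_s)\,ds-\int_t^TZ_s\cdot dW_s^{\hat\alpha}.
\]
By \eqref{eq:Lu} and $|b|\le Cq$, this implies $Y_t\ge c\,\E^{\hat\alpha}[\int_t^T|\hat\alpha_s|^2ds\mid\cF_t]$. The BMO bound follows, and so does $u\ge0$, because $m>0$. The upper bound on $u$ follows from the maximum principle, since $-\partial_tu-\Delta u=f-H\le CK^r$.
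\end{proof}

\begin{lemma}\label{lem:grad}
We have $\|Du\|_\infty\le CA^2K^{r/2}$.
\end{lemma}

\begin{proof}
Let $P=C_0A^2K^{r/2}$, with $C_0\ge1$ to be chosen. Put $s_0=2A/P$ and $\omega(s)=Ps-Ps^2/(2s_0)$. On $[0,s_0]$ we have $0\le\omega'\le P$ and $\omega''=-P^2/(2A)$, and $\omega(s_0)=A$. It suffices to show that
\[
\Psi(t,x,y)=u(t,x)-u(t,y)-\omega(|x-y|)
\]
is nonpositive for $x,y\in\R^d$ with $|x-y|\le s_0$.

Suppose not. By periodicity $\Psi$ attains a positive maximum, and at that point $t<T$ and $0<|x-y|<s_0$. Let $e=(x-y)/|x-y|$. Then $\partial_t\Psi\le0$ and $Du(t,x)=Du(t,y)=\omega'e$. We add the second order conditions in the direction $(e,-e)$ and in the directions $(\eta,\eta)$, where $\eta$ runs over an orthonormal basis of $e^\perp$. This gives $\Delta u(t,x)-\Delta u(t,y)\le4\omega''$. The equation for $u$ and \eqref{eq:H} now yield
\[
0\le-\partial_t\Psi\le4\omega''+Cs_0(1+P^2)+CK^r\le-\frac{2P^2}A+CAP+CK^r .
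\]
The right-hand side is negative if $C_0$ is large, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:sob}
There is $c_d>0$ with the following property. If $\psi\in H^1(\T^d)$ is nonnegative, $\tau\in(0,1]$, $\lambda>0$ and $|\{\psi>\lambda\}|\le c_d\tau^{d/2}$, then
\[
\int\psi^2\le\tau\int|D\psi|^2+2\lambda^2 .
\]
\end{lemma}

\begin{proof}
The inequalities of H\"older and Sobolev give
\[
\int\psi^2\le\lambda^2+C_d|\{\psi>\lambda\}|^{2/d}\int(\psi^2+|D\psi|^2).
\]
It suffices to choose $c_d$ with $C_dc_d^{2/d}\le1/2$.
\end{proof}

\subsection{Comparison with the uncontrolled law}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $M=2\|m_0\|_\infty$ and $\gamma=1/(2\Lambda)$. As $f$ is positive and nondecreasing,
\begin{equation}\label{eq:sign}
f(m)(m-M)\ge-Mf(M).
\end{equation}
Let $E$ denote either $u$ or $e^{\gamma u}$. Then $E\ge0$. We also have $\cL E\le0$, by \eqref{eq:Lu} and
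\begin{equation}\label{eq:Lexp}
\cL e^{\gamma u}=\gamma e^{\gamma u}(\cL u+\gamma|Du|^2)\le-\gamma e^{\gamma u}f .
\end{equation}
Put $\varphi(t)=\int E(t)(m(t)-M)$. We claim that
\begin{equation}\label{eq:claim}
\varphi'\le C\ \text{ on }[0,T]\quad\Longrightarrow\quad\sup_t\int E(t)\le C .
\end{equation}
Indeed, $\varphi(T)\ge-M$, so the hypothesis gives $\varphi\ge-C$ on $[0,T]$. Since $M-m_0\ge m_0$, we get $\int E(0)m_0\le-\varphi(0)\le C$. By \eqref{eq:dynkin}, $\int Em$ is nonincreasing in time. Hence $M\int E=\int Em-\varphi\le C$.

First take $E=u$. By \eqref{eq:H}, \eqref{eq:Lu} and \eqref{eq:sign},
\[
\varphi'=\int m\,\cL u-M\int(H-f)\le-\int f(m)(m-M)+C\le C .
\]
Therefore $\sup_t\int u(t)\le C$.

Now take $E=e^{\gamma u}$. We have $(\partial_t+\Delta)E=\gamma E(H-f+\gamma|Du|^2)$. Together with \eqref{eq:Lexp}, this gives
\begin{align*}
\varphi'&\le-\gamma\int Ef(m)(m-M)-M\gamma\int EH-M\gamma^2\int E|Du|^2\\
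&\le C\int E-4M\int|D\sqrt E|^2 .
\end{align*}
The first step shows that $|\{\sqrt{E(t)}>\lambda\}|\le C/\log\lambda$ for $\lambda>1$. We apply Lemma \ref{lem:sob} to $\psi=\sqrt{E(t)}$, with a small $\tau$ and a large $\lambda$ depending only on the data. It yields $\varphi'\le C$, and \eqref{eq:claim} gives $\sup_t\int e^{\gamma u(t)}\le C$.

By Lemmas \ref{lem:bmo} and \ref{lem:grad}, $\|Du\|_\infty\le CK^{3r}$. At a time when $u$ attains its maximum $A-1$, we therefore have $u\ge A-2$ on a ball of radius $cK^{-3r}$. Hence $e^{\gamma A}K^{-3rd}\le C$, that is,
\begin{equation}\label{eq:log}
A\le C\log(2+K).
\end{equation}
The bound on $\hat\alpha$ follows from Lemma \ref{lem:bmo}.
\end{proof}

From now on, we write
\[
P\lessapprox Q\qquad\text{to mean}\qquad P\le CA^{C}Q .
\]
We often use the following consequence of Young's inequality: if $P,Q\in[0,\infty)$ and $P\lessapprox Q+\sqrt{PQ}$, then $P\lessapprox Q$.

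\subsection{Location of a large maximum}

The BMO bound limits the mass that can gather in a short time.

\begin{lemma}\label{lem:initial}
For $t\in[0,T]$, $x_1\in\T^d$ and $0<\rho\le1/4$,
\[
\int_{B_\rho(x_1)}m(t)\le C(\rho^2+At)^{d/2}.
\]
\end{lemma}

\begin{proof}
We write $(\int_0^T|\hat\alpha_s|^2ds)^d$ as $d!$ times an integral over ordered times, and condition successively. This gives the energy inequality
\[
\E^{\hat\alpha}\Big[\Big(\int_0^T|\hat\alpha_s|^2ds\Big)^d\,\Big|\,\cF_0\Big]\le d!\,\|\hat\alpha\|_{BMO}^{2d}\le CA^d .
\]
Since $|X_t-X_0|^2\le2t\int_0^T|\hat\alpha_s|^2ds+4|W^{\hat\alpha}_t|^2$, it follows that
\[
\E^{\hat\alpha}\big[|X_t-X_0|^{2d}\mid\cF_0\big]\le C(At)^d .
\]
Let $\lambda^2=\rho^2+At$, and let $\delta(x)$ be the distance from $x$ to $x_1$ on the torus. If $\delta(x)\ge2\lambda$, a particle started at $x$ must travel at least $\delta(x)/2$ to reach $B_\rho(x_1)$. By Markov's inequality, it lies in that ball at time $t$ with probability at most $C(\lambda/\delta(x))^{2d}$. Therefore
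\[
\int_{B_\rho(x_1)}m(t)\le C\|m_0\|_\infty\int_{\R^d}\min\{1,(\lambda/|y|)^{2d}\}\,dy\le C\lambda^d.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:peak}
Let $\rho=A^{-2}K^{-r/2}$. There is $K_0$, depending only on the data, such that if $K\ge K_0$, then $\rho\le1/4$ and some $(t_1,x_1)\in(0,T]\times\T^d$ satisfies
\[
\fint_{B_\rho(x_1)}m(t_1)\ge cK,\qquad At_1\ge cK^{2/d}\rho^2 .
\]
\end{lemma}

\begin{proof}
Take $K_0\ge2\|m_0\|_\infty$ so large that $\rho\le1/4$. Let $m(t_0,x_1)=K$. By Lemma \ref{lem:grad}, $|b|\le C/\rho$. For $0\le\tau\le t_0$, Duhamel's formula gives
\[
K\le\big(e^{\tau\Delta}m(t_0-\tau)\big)(x_1)+CK\sqrt\tau/\rho .
\]
Fix $c_0\le1/(8d)$ so small that the last term is at most $K/4$ whenever $\tau\le c_0\rho^2$. If $t_0\le c_0\rho^2$, the choice $\tau=t_0$ gives $3K/4\le\|m_0\|_\infty$, which is excluded.

We may therefore take $\tau=c_0\rho^2$ and $t_1=t_0-\tau>0$. The heat kernel on $\R^d$ at time $\tau$ is bounded by $C\rho^{-d}$, and its mass outside $B_\rho(0)$ is at most $2d\tau/\rho^2\le1/4$. Hence
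\[
\frac K2\le C\rho^{-d}\int_{B_\rho(x_1)}m(t_1).
\]
Lemma \ref{lem:initial} now gives $K^{2/d}\rho^2\le C(\rho^2+At_1)$. The second claim follows for $K_0$ large.
\end{proof}

\section{Local estimates under the optimal law}\label{sec:local}

Fix $(t_1,x_1)\in(0,T]\times\T^d$, and let $R_*=\frac14\min\{1,\sqrt{t_1}\}$. For $0<R\le R_*$ put
\[
I_R=(t_1-R^2,t_1+R^2)\cap[0,T],\qquad Q_R=I_R\times B_R(x_1),\qquad\cM_R=\iint_{Q_R}m .
\]
Then $R^2\le|I_R|\le2R^2$. These cylinders stay away from the initial time, but they may reach the terminal time.

Given $R$, let $\zeta$ be a smooth function with values in $[0,1]$ and compact support in $(t_1-R^2,t_1+R^2)\times B_R(x_1)$. We require that $\zeta=1$ on $Q_{R/2}$ and that $|D\zeta|^2+|D^2\zeta|+|\partial_t\zeta|\le CR^{-2}$. We write
\[
\br{\phi}_k=\iint_{Q_R}\zeta^k\phi\,m,\qquad S=R^{-4}\cM_R,
\]
so that $\br1_0=\cM_R$. For each fixed real $k\ge2$,
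\begin{equation}\label{eq:cut}
|D\zeta^k|\le CR^{-1}\zeta^{k-1},\qquad|D^2\zeta^k|\le CR^{-2}\zeta^{k-2},\qquad|\cL\zeta^k|\le C\big(R^{-2}\zeta^{k-2}+R^{-1}\zeta^{k-1}q\big).
\end{equation}

Let $\phi\in C^{1,2}$ be nonnegative and vanish near $t=0$. Since $u(T)=0$, we have $\iint m\,\cL(u\phi)=0$. Expanding the product and using \eqref{eq:Lu}, we obtain
\begin{equation}\label{eq:emery}
\frac1{2\Lambda}\iint mq^2\phi\le\iint m\big(A|\cL\phi|+2q|D\phi|\big).
\end{equation}
This plays the role of \'Emery's inequality for the BMO martingale $\int Z\cdot dW^{\hat\alpha}$.

\subsection{A scale invariant bound on the mass}

\begin{lemma}\label{lem:first}
For $R\le R_*$ we have $\br{q^2}_2\lessapprox R^{-2}\cM_R$ and $\cM_{R/2}\lessapprox R^{d+2-2/r}$.
\end{lemma}

\begin{proof}
For $k\ge2$, the choice $\phi=\zeta^k$ in \eqref{eq:emery} gives
\[
\br{q^2}_k\le CA\big(R^{-2}\br1_{k-2}+R^{-1}\br q_{k-1}\big).
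\]
As $\br q_{k-1}^2\le\br{q^2}_k\br1_{k-2}$, it follows that $\br{q^2}_k\le CA^2R^{-2}\br1_{k-2}$. The case $k=2$ is the first claim. For $k=2+2/r$, we use $q^2\ge cm^r$ and Jensen's inequality to get
\[
\Big(\fint_{Q_R}\zeta^{2/r}m\Big)^{r+1}\le\fint_{Q_R}\big(\zeta^{2/r}m\big)^{r+1}\le CA^2R^{-2}\fint_{Q_R}\zeta^{2/r}m .
\]
Thus $\fint_{Q_R}\zeta^{2/r}m\lessapprox R^{-2/r}$, which gives the second claim.
\end{proof}

\subsection{Variations in space}

\begin{lemma}\label{lem:second}
For $R\le R_*$,
\begin{align}
\br{|D^2u|^2+mf'|Dw|^2+|D^2w|^2+|Dw|^4}_4&\lessapprox S,\label{eq:second}\\
\br{|\partial_tu|^2+|\partial_tw|^2}_4+\int(\zeta^4mf)(T)&\lessapprox S.\label{eq:secondtime}
\end{align}
\end{lemma}

\begin{proof}
Let $\cW=\br{|Dw|^4}_4$. By Lemma \ref{lem:first}, the bound $R\le1$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
\br{q^2}_4\le R^{-2}\br{q^2}_2\lessapprox S,\qquad R^{-2}\br{|Dw|^2}_2+R^{-1}\br{q|Dw|^2}_3\lessapprox\sqrt{S\cW}.
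\end{equation}
We sum over repeated indices.

\emph{Step 1: the value function.} Applying $\Delta$ to the equation for $u$, we find
\begin{align*}
\cL\Delta u&=H_{p_jp_l}\,\partial_{ij}u\,\partial_{il}u+2H_{p_jx_i}\,\partial_{ij}u+H_{x_ix_i}-\Delta(f(m))\\
&\ge\frac{|D^2u|^2}{2\Lambda}-Cq^2-\Delta(f(m)).
\end{align*}
Since $\Delta u(T)=0$, we have $\iint m\,\cL(\zeta^4\Delta u)=0$. We expand the product and integrate the term $2mD\zeta^4\cdot D\Delta u$ by parts. This gives
\[
\frac{\br{|D^2u|^2}_4}{2\Lambda}+\iint f'Dm\cdot D(\zeta^4m)\le C\br{q^2}_4+\iint m\Delta u\,\big(2\Delta\zeta^4+2D\zeta^4\cdot Dw-\cL\zeta^4\big).
\]
By \eqref{eq:f} we have $mf'\le Cq^2$. The second term on the left is therefore at least
\[
\tfrac12\br{mf'|Dw|^2}_4-CR^{-2}\br{q^2}_2 .
\]
By \eqref{eq:cut}, the last bracket on the right is at most $C\zeta^2(R^{-2}+R^{-1}\zeta q+R^{-1}\zeta|Dw|)$ in absolute value. Young's inequality and \eqref{eq:lower} then yield
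\begin{equation}\label{eq:step1}
\br{|D^2u|^2+mf'|Dw|^2}_4\lessapprox S+\sqrt{S\cW}.
\end{equation}

\emph{Step 2: the density.} The function $w=\log m$ solves
\begin{equation}\label{eq:w}
\partial_tw=\Delta w+|Dw|^2+b\cdot Dw+\dv b .
\end{equation}
Let $\tilde\cL=\partial_t-\Delta-(2Dw+b)\cdot D$. For smooth $\phi$ we have
\[
m\tilde\cL\phi=\partial_t(m\phi)-\Delta(m\phi)-\dv(m\phi b),
\]
and hence
\[
\iint\zeta^4m\,\tilde\cL\phi=\int(\zeta^4m\phi)(T)-\iint m\phi\,\cL\zeta^4 .
\]
Differentiating \eqref{eq:w} gives $m\tilde\cL\partial_iw=\dv(m\,\partial_ib)$. For $\phi=\frac12|Dw|^2$, it follows that
\[
m\tilde\cL\phi=-m|D^2w|^2+\partial_iw\,\dv(m\,\partial_ib).
\]
The term at time $T$ is nonnegative, so
\[
\br{|D^2w|^2}_4\le\frac12\iint m|Dw|^2\cL\zeta^4-\iint m\,\partial_ib\cdot D(\zeta^4\partial_iw).
\]
Assumption \ref{asmp}(i) gives $|Db|\le C(1+|Du|+|D^2u|)$. Using Young's inequality, \eqref{eq:cut}, \eqref{eq:lower} and \eqref{eq:step1}, we obtain
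\begin{equation}\label{eq:step2}
\br{|D^2w|^2}_4\lessapprox S+\sqrt{S\cW}.
\end{equation}
On the other hand, a standard integration by parts gives
\[
\cW=\iint\zeta^4|Dw|^2Dw\cdot Dm\le C\br{|Dw|^2|D^2w|}_4+CR^{-1}\br{|Dw|^3}_3 .
\]
By Young's inequality, $\cW\le C\br{|D^2w|^2}_4+CS$. With \eqref{eq:step2} this shows $\cW\lessapprox S$. Now \eqref{eq:second} follows from \eqref{eq:step1} and \eqref{eq:step2}.

\emph{Step 3: the time derivatives.} Since $0\le u\le A$,
\begin{align*}
\br{|Du|^4}_4&=-\iint u\dv\big(\zeta^4m|Du|^2Du\big)\\
&\le CA\Big(\br{|Du|^2|D^2u|+|Du|^3|Dw|}_4+R^{-1}\br{|Du|^3}_3\Big).
\end{align*}
Young's inequality and \eqref{eq:second} give $\br{|Du|^4}_4\lessapprox S$. Equation \eqref{eq:w} then gives $\br{|\partial_tw|^2}_4\lessapprox S$.

By \eqref{eq:f} we have $|\partial_t(mf)|\le Cmf|\partial_tw|$. Therefore
\begin{equation}\label{eq:mf}
\iint|\partial_t(\zeta^4mf)|\le C\br{f|\partial_tw|}_4+CR^{-2}\br{q^2}_2\lessapprox\sqrt{S\br{f^2}_4}+S .
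\end{equation}
We multiply $f=H-\Delta u-\partial_tu$ by $\zeta^4mf$ and integrate by parts in time, using $u(T)=0$:
\[
\br{f^2}_4=\br{f\,(H-\Delta u)}_4+\iint u\,\partial_t(\zeta^4mf)\lessapprox\sqrt{S\br{f^2}_4}+S .
\]
Thus $\br{f^2}_4\lessapprox S$, and the equation for $u$ gives $\br{|\partial_tu|^2}_4\lessapprox S$. Finally, $\int(\zeta^4mf)(T)$ is at most the left-hand side of \eqref{eq:mf}.
\end{proof}

\subsection{Variations in time}

\begin{lemma}\label{lem:third}
For $R\le R_*$ we have $\br{mf'|\partial_tw|^2}_6\lessapprox R^{-6}\cM_R$.
\end{lemma}

\begin{proof}
The functions $v=\partial_tu$ and $\mu=\partial_tm=m\,\partial_tw$ solve the linearized system
\begin{equation}\label{eq:lin}
\cL v=-f'\mu,\qquad\partial_t\mu-\Delta\mu-\dv(\mu b)=\dv(mH_{pp}Dv).
\end{equation}
Put
\[
\cD=\br{H_{pp}Dv\cdot Dv+mf'|\partial_tw|^2}_6,\qquad\cN=\br{q^2v^2}_6,\qquad S'=R^{-6}\cM_R .
\]
By \eqref{eq:secondtime},
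\begin{equation}\label{eq:vS}
R^{-2}\br{v^2+|\partial_tw|^2}_4\lessapprox S' .
\end{equation}

\emph{Step 1: we show that $\cN\lessapprox\cD+S'$.} Take $\phi=\zeta^6v^2$ in \eqref{eq:emery}. We have
\[
\cL\phi=2\zeta^6|Dv|^2-2\zeta^6v\,mf'\partial_tw+v^2\cL\zeta^6+4v\,Dv\cdot D\zeta^6 .
\]
We estimate the four terms in order, using $mf'\le Cq^2$, \eqref{eq:cut}, \eqref{eq:vS} and the Cauchy--Schwarz inequality:
\[
\iint m|\cL\phi|\lessapprox\cD+\sqrt{\cN\cD}+\big(S'+\sqrt{S'\cN}\big)+\sqrt{S'\cD}.
\]
In the same way, $\iint mq|D\phi|\lessapprox\sqrt{\cN\cD}+\sqrt{S'\cN}$. Hence $\cN\lessapprox\cD+S'+\sqrt{\cN(\cD+S')}$, which proves the claim.

\emph{Step 2: duality.} We test the second equation of \eqref{eq:lin} with $\zeta^6v$ and use the first. This gives
\[
\cD=-\int(\zeta^6v\mu)(T)+\iint m\Big(\partial_tw\,\big(v\cL\zeta^6+2D\zeta^6\cdot Dv\big)-vH_{pp}Dv\cdot D\zeta^6\Big).
\]
By \eqref{eq:cut} and \eqref{eq:vS}, the double integral is at most
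\begin{multline*}
CR^{-2}\br{|v||\partial_tw|}_4+CR^{-1}\br{q|v||\partial_tw|+(|v|+|\partial_tw|)|Dv|}_5\\
\lessapprox S'+\sqrt{S'\cN}+\sqrt{S'\cD}.
\end{multline*}

\emph{Step 3: the terminal term.} Let $H_0=H(\cdot,0)$ and $b_0=H_p(\cdot,0)$. At time $T$ we have $-v=f-H_0$ and $\mu=\Delta m+\dv(mb_0)$. At that time,
\[
f\mu=\Delta F(m)-f'|Dm|^2+b_0\cdot DF(m)+mf\dv b_0 .
\]
We drop the nonpositive term $-f'|Dm|^2$ and integrate by parts. With all integrands evaluated at time $T$,
\begin{align*}
-\int\zeta^6v\mu\le{}&\int F(m)\big(\Delta\zeta^6-\dv(\zeta^6b_0)\big)+\int\zeta^6mf\dv b_0\\
&-\int m\,(\Delta-b_0\cdot D)(\zeta^6H_0).
\end{align*}
Since $0\le F(m)\le mf$ and $f\ge1$, the right-hand side is at most $CR^{-2}\int(\zeta^4mf)(T)$. This is $\lessapprox S'$ by \eqref{eq:secondtime}.

The three steps give $\cD\lessapprox S'+\sqrt{S'\cD}$, and hence $\cD\lessapprox S'$.
\end{proof}

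\subsection{Combining two scales}

The next result is the only place where the condition $(d-4)r<2$ is used.

\begin{proposition}\label{prop:twoscale}
Suppose that $\sigma=4+2/r-d$ is positive, and let $\kappa=\sigma^2/(2+\sigma)$. Then
\[
\fint_{B_\rho(x_1)}m(t_1)^{r+1}\lessapprox\rho^{-2-2/r}\Big(\frac\rho{R_*}\Big)^{\kappa}\qquad\text{for }0<\rho\le R_*/4 .
\]
\end{proposition}

\begin{proof}
Let $G=\max\{m,1\}^{(r+1)/2}$. Assumption \ref{asmp}(ii) gives, almost everywhere,
\[
G^2\le1+Cmq^2,\qquad|DG|^2\le Cm^2f'|Dw|^2,\qquad|\partial_tG|^2\le Cm^2f'|\partial_tw|^2 .
\]
Put $R_1=R_*/4$ and let $s\le R_1$. Lemma \ref{lem:first} with $R=4s$ gives $\cM_{2s}\lessapprox s^{d+2-2/r}$. Lemmas \ref{lem:first}, \ref{lem:second} and \ref{lem:third} with $R=2s$ then show that
\begin{equation}\label{eq:G}
\iint_{Q_s}\big(s^{-2}G^2+|DG|^2+s^2|\partial_tG|^2\big)\lessapprox s^{d-2-2/r}=s^{2-\sigma}.
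\end{equation}

Now let $\rho\le s\le R_1$. By the fundamental theorem of calculus in time,
\[
\int_{B_\rho(x_1)}G(t_1)^2\le\frac2{|I_s|}\int_{I_s}\int_{B_\rho(x_1)}G^2+2|I_s|\iint_{Q_{R_1}}|\partial_tG|^2 .
\]
At each time, H\"older's inequality on $B_\rho(x_1)$ and Sobolev's inequality on $B_s(x_1)$ give
\[
\int_{B_\rho(x_1)}G^2\le C\rho^2\int_{B_s(x_1)}\big(|DG|^2+s^{-2}G^2\big).
\]
We apply \eqref{eq:G} at scale $s$ to the first term and at scale $R_1$ to the second:
\[
\int_{B_\rho(x_1)}G(t_1)^2\lessapprox\rho^2s^{-\sigma}+s^2R_1^{-\sigma}.
\]
For $s=\rho^{2/(2+\sigma)}R_1^{\sigma/(2+\sigma)}$, both terms equal $\rho^{2-\sigma}(\rho/R_1)^\kappa$. The claim follows, since $m^{r+1}\le G^2$ and $2-\sigma-d=-2-2/r$.
\end{proof}

\section{Existence and uniqueness of classical solutions}\label{sec:exist}

\subsection{The bound on the density in low dimension}

\begin{proposition}\label{prop:apriori}
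Under the hypotheses of Theorem \ref{thm:main}, every smooth solution satisfies $\|m\|_\infty\le C$.
\end{proposition}

\begin{proof}
We may assume $K\ge K_0$. Take $\rho$ and $(t_1,x_1)$ from Lemma \ref{lem:peak}, and let $\eta=\min\{1/d,r/2\}$. Then
\[
\frac\rho{R_*}\le4\rho+\frac{4\rho}{\sqrt{t_1}}\le C\sqrt A\,K^{-\eta}.
\]
By \eqref{eq:log}, either $K\le C$ or the right-hand side is at most $1/4$. In the second case, Jensen's inequality and Proposition \ref{prop:twoscale} give
\[
K^{r+1}\le C\fint_{B_\rho(x_1)}m(t_1)^{r+1}\lessapprox\rho^{-2-2/r}K^{-\eta\kappa}\lessapprox K^{r+1-\eta\kappa}.
\]
Using \eqref{eq:log} again, we get $K^{\eta\kappa}\le C(\log(2+K))^C$. Hence $K\le C$.
\end{proof}

\subsection{The bound on the density for nearly isotropic Hamiltonians}

We repeat the comparison used for Theorem \ref{thm:log}, with a higher power of the density.

\begin{proposition}\label{prop:aprioriiso}
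Under the hypotheses of Theorem \ref{thm:iso}, every smooth solution satisfies $\|m\|_\infty\le C$.
\end{proposition}

\begin{proof}
We keep the normalization of Section \ref{sec:log}. Put
\[
k=1+\frac{rd}2,\qquad n=k-\frac12,\qquad\epsilon=\frac1{10k}=\frac1{10+5rd},\qquad z=hu\ge0 .
\]
Integrating \eqref{eq:iso} gives $|H-h|p|^2|\le\frac\epsilon2h|p|^2+C(1+|p|)$. We also have $|Dz-hDu|\le CA$ and
\[
\partial_tz+\Delta z=h(H-f)+2Dh\cdot Du+u\Delta h .
\]
We can therefore write
\[
b=2Dz+e,\qquad\partial_tz+\Delta z=|Dz|^2-hf+e_0,
\]
where
\[
|e|\le\epsilon|Dz|+CA,\qquad|e_0|\le\epsilon|Dz|^2+CA^2 .
\]

Let $\Theta=m^ke^{nz}$, $\Theta_0=e^{nz}$ and $U=Dw+Dz$. Integration by parts gives
\begin{align*}
\frac d{dt}\int\Theta={}&-k\int\Theta\big((k-1)Dw+nDz\big)\cdot(Dw+2Dz+e)\\
&+n\int\Theta\big((kDw+nDz)\cdot Dz+|Dz|^2-hf+e_0\big)\\
={}&\int\Theta\Big(-k(k-1)|U|^2-\tfrac14|Dz|^2-nhf-k\big((k-1)U+\tfrac12Dz\big)\cdot e+ne_0\Big).
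\end{align*}
By Young's inequality, the last two terms in the bracket add up to at most
\[
\tfrac12k(k-1)|U|^2+(k^2\epsilon^2+2k\epsilon)|Dz|^2+CA^2 .
\]
Here $k^2\epsilon^2+2k\epsilon=0.21<1/4$. Since $|D\sqrt\Theta|^2\le C\Theta(|U|^2+|Dz|^2)$, we obtain
\[
\frac d{dt}\int\Theta\le-n\int hf\Theta+CA^2\int\Theta-c\int|D\sqrt\Theta|^2 .
\]
Similarly, $\frac d{dt}\int\Theta_0=n\int\Theta_0((n+1)|Dz|^2-hf+e_0)$, so that
\[
-\frac d{dt}\int\Theta_0\le n\int hf\Theta_0+CA^2\int\Theta_0-c\int|D\sqrt{\Theta_0}|^2 .
\]

By Theorem \ref{thm:log}, the identity $\int m=1$ and the Cauchy--Schwarz inequality, there is $\beta>0$, depending only on the data, such that $\sup_t\int(\Theta^\beta+\Theta_0^\beta)\le C$. By Markov's inequality, Lemma \ref{lem:sob} therefore applies to $\sqrt\Theta$ and $\sqrt{\Theta_0}$, with $\tau$ a small multiple of $A^{-2}$ and with $\lambda\lessapprox1$. This gives
\begin{equation}\label{eq:Theta}
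\frac d{dt}\int\Theta\le-n\int hf\Theta+CA^C,\qquad-\frac d{dt}\int\Theta_0\le n\int hf\Theta_0-C_1\int\Theta_0+CA^C,
\end{equation}
where we may choose $C_1=n\|h\|_\infty f(M)$, with $M=2\|m_0\|_\infty$.

Let $\varphi=\int(\Theta-M^k\Theta_0)$. Since $f(m)(m^k-M^k)\ge-M^kf(M)$, the two inequalities in \eqref{eq:Theta} give $\varphi'\le CA^C$. Also $\varphi(T)\ge-M^k$. As $M^k\ge2m_0^k$, we conclude that
\[
\int\Theta(0)\le-\varphi(0)\lessapprox1 .
\]
The first inequality in \eqref{eq:Theta} now yields $\sup_t\int m(t)^k\le\sup_t\int\Theta(t)\lessapprox1$.

If $K\ge K_0$, Lemma \ref{lem:peak} and Jensen's inequality give $K^k\rho^d\lessapprox1$. Since $K^k\rho^d=KA^{-2d}$, this means $K\le CA^C$. By \eqref{eq:log}, $K\le C$.
\end{proof}

\subsection{Continuation and verification}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:iso} and of Corollary \ref{cor:control}]
\emph{Existence.} For $\theta\in[0,1]$, consider \eqref{eq:mfg} with the same $f$ and with the data
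\[
H^\theta=\theta H+(1-\theta)\frac{|p|^2}2,\qquad g^\theta=\theta g,\qquad m_0^\theta=\theta m_0+1-\theta .
\]
Assumption \ref{asmp} holds uniformly in $\theta$. If $H$ satisfies \eqref{eq:iso}, then so does $H^\theta$, with $h^\theta=\theta h+(1-\theta)/2$. All the constants above can thus be chosen independently of $\theta$. Let $\mathcal S$ be the set of $\theta$ for which a smooth solution exists. It contains $0$, with $m=1$ and $u=f(1)(T-t)$.

We show that $\mathcal S$ is closed, using the linear parabolic theory of \cite[Chapters III and IV]{LSU}. By Proposition \ref{prop:apriori} or \ref{prop:aprioriiso}, and by Lemmas \ref{lem:bmo} and \ref{lem:grad}, the functions $m$, $u$ and $Du$ are bounded uniformly over $\theta\in\mathcal S$. Then $\partial_tu+\Delta u$ is bounded, so $Du$ is bounded in a parabolic H\"older space. The density solves a divergence form equation with bounded drift. It is therefore bounded in a H\"older space by the De Giorgi--Nash estimate. It is bounded away from zero by the Gaussian lower bound for the fundamental solution \cite{Aro}. Thus $f(m)$ is bounded in a H\"older space. Schauder estimates, applied alternately to the two equations, bound all derivatives of $u$ and $m$. The Arzel\`a--Ascoli theorem shows that $\mathcal S$ is closed.

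To see that $\mathcal S$ is open, we apply the implicit function theorem in $(C^{1+\nu/2,2+\nu})^2$, for some $\nu\in(0,1)$. The linearization at a solution is the map
\[
(v,\mu)\mapsto\big(-\cL v-f'\mu,\ \ \partial_t\mu-\Delta\mu-\dv(\mu b+mH^\theta_{pp}Dv),\ \ v(T),\ \ \mu(0)\big),
\]
with values in $(C^{\nu/2,\nu})^2\times(C^{2+\nu})^2$. Without the compact term $f'\mu$, it is triangular and invertible by Schauder theory. It is therefore Fredholm of index zero. If $(v,\mu)$ lies in its kernel, integrating $\frac d{dt}\int v\mu$ over $[0,T]$ gives
\[
\iint\big(mH^\theta_{pp}Dv\cdot Dv+f'\mu^2\big)=0 .
\]
Hence $Dv=0$. The second equation then gives $\mu=0$, and the first gives $v=0$. So the linearization is invertible. The nearby solutions have $m>0$ and are smooth by Schauder estimates. We conclude that $\mathcal S=[0,1]$.

\emph{Optimality.} We argue as in \cite[Theorem 2.10]{CTZ}. Let $(u,m)$ be any smooth solution and let $\alpha\in\mathbb A$. It\^o's formula for $u(t,X_t)$ under $\P^\alpha$ gives
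\begin{align*}
J(\alpha)={}&\int u(0)m_0+\iint\big(F(m^\alpha)-f(m)m^\alpha\big)\\
&+\E^\alpha\Big[\int_0^TL(X_t,\alpha_t)+\alpha_t\cdot Du(t,X_t)+H(X_t,Du(t,X_t))\,dt\Big].
\end{align*}
As $F$ is convex, the integrand of the double integral is smallest when $m^\alpha=m$. As $L_{aa}\ge\Lambda^{-1}I$, the last integrand is at least $|\alpha_t-\hat\alpha_t|^2/(2\Lambda)$, and it vanishes when $\alpha_t=\hat\alpha_t$. By Girsanov's theorem,
\[
\mathcal H(\P^\alpha\,\|\,\P^{\hat\alpha})=\frac14\E^\alpha\Big[\int_0^T|\alpha_t-\hat\alpha_t|^2dt\Big].
\]
This proves \eqref{eq:gap}, and shows that $\hat\alpha$ is the unique minimizer up to $dt\times\P$ null sets.

\emph{Uniqueness.} Two smooth solutions give the same optimal law, and hence the same $m$. The comparison principle for the first equation of \eqref{eq:mfg} shows that they have the same $u$.
\end{proof}

\end{document}
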